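# Automorphic points fill the polarized deformation space

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Fix an odd prime $p$, a CM field $E$ with maximal totally real subfield $F$, an integer $n\ge2$ and a continuous semisimple representation
$$\bar\rho:G_E\longrightarrow \mathrm{GL}_n(\overline{\mathbb F}_p).$$
Let $S$ be a finite set of finite places of $F$, containing those above $p$ and those at which $E$ or $\bar\rho$ ramifies. Call $\rho$ *polarized* if $\rho^\vee\simeq\rho^c\otimes\varepsilon^{n-1}$, with $\varepsilon$ the cyclotomic character. The semisimple polarized lifts of $\bar\rho$ unramified outside $S$ are the points of the rigid generic fibre of a pseudodeformation ring $R^{\rm pol}$. A point is *automorphic* if it comes from a regular algebraic, conjugate self-dual, cuspidal representation of $\mathrm{GL}_n(\mathbb A_E)$. We determine the Zariski closure of these points.

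Automorphic points are *odd* [BC2]: for every complex conjugation, the polarization is given by a symmetric pairing. Let $R^{\rm odd}$ be the quotient of $R^{\rm pol}$ by the functions vanishing at all odd points, and let $\mathcal X^{\rm odd}$ be its generic fibre. When $\bar\rho$ is automorphic and is a sum of distinct polarized irreducible representations, every point is odd.

**Hypothesis 1.1.**

1. The places of $F$ above $p$ are unramified over $\mathbb Q$ and split in $E$.
2. Either $n$ is odd or $4$ divides $n[F:\mathbb Q]$. There is then a unitary group $G$ in $n$ variables for $E/F$, compact at infinity and quasi-split at all finite places.
3. $\bar\rho$ comes from an automorphic representation of $G$, of any weight and level, possibly endoscopic.
4. The extension $E_0/E$ cut out by $\mathrm{ad}\,\bar\rho$ does not contain $\zeta_p$.

**Theorem 1.2.** *Assume Hypothesis 1.1. The crystalline automorphic points are Zariski dense in $\mathcal X^{\rm odd}$, which is equidimensional of dimension $[F:\mathbb Q]\frac{n(n+1)}2$.*

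We deduce this from a statement about Hecke algebras.

**Theorem 1.3.** *Assume Hypothesis 1.1. For a suitable tame level, $R^{\rm odd}$ is isomorphic to the Hecke algebra of the completed cohomology of $G$, localized at $\bar\rho$. Every odd point, reducible or not, has a nonzero eigenspace in this completed cohomology.*

**Corollary 1.4.** *Assume (1), (2) and $p\ge5$. Both theorems hold for every sum $\bar\rho$ of characters $\bar\chi_i$ with $\bar\chi_i\bar\chi_i^c=\bar\varepsilon^{1-n}$, distinct or not.*

The first density theorem is due to Gouvêa and Mazur [GM], who introduced the infinite fern to treat unobstructed two-dimensional representations of $G_{\mathbb Q}$. Böckle [Bö] extended it under Taylor–Wiles hypotheses. Chenevier [Ch] conjectured density in the polarized setting and constructed the fern for $n=3$. For general $n$, Hellmann–Margerin–Schraen [HMS] showed that the closure of the automorphic points is a union of components. Hernandez–Schraen [HS] proved this with no condition on the image of $\bar\rho$.

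To reach *all* components, both papers use a theorem of Allen [Al2]. It requires an adequate residual image, unobstructed local deformations at $p$, and a potentially diagonalizable automorphic lift [HS, Cor. 8.13]. Theorem 1.2 removes these three conditions. In exchange we impose (2) and (4), which that corollary does not need. Condition (4) allows scalar $\bar\rho$ but excludes, for instance, $1\oplus\bar\varepsilon^{-1}$.

For reducible $\bar\rho$, most lifting theorems concern rank two: see Skinner–Wiles [SW], Pan [Pa], Thorne [Th2] and Dotto–Thorne [DT]. In higher rank, [ANT] treats ordinary representations with a Steinberg place and multiplicity-free reduction.

Our proof does not use eigenvarieties. It has four steps.

1. *Completed homology has maximal depth over the Hecke algebra* (§§2, 4). Gee and Newton [GN] explained why a bound on Gelfand–Kirillov dimension gives such a statement. We obtain the bound from symbols of Casimir operators, as Sorgdrager [So] does for $\mathrm{GL}_2$, following [DPS].
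2. *Any two lifts with big image can be joined in a patched deformation space* (§5). They are joined through a point of characteristic $p$ at which this space is smooth over the local deformation rings. Patched Galois groups appear in [DT], which also records Pan's suggestion of using points that lie over the closed point of the local rings. Ultraprimes come from [Sw]. We use a trick of Neukirch [Ne] and ideas from the relative deformation theory of [FKP].
3. *Every odd point is a limit of patched points with big image* (§6).
4. *The components away from $p$ can be changed* (§§3, 7). Here we adapt ideas of Taylor [Ta], Manning–Shotton [MS] and Brochard [Br]. This yields an automorphy lifting theorem, Theorem 8.1, which allows reducible $\bar\rho$, any potentially semistable component at $p$, and any ramification elsewhere.

**Notation.** Put $d=[F:\mathbb Q]$, $\nu=d\frac{n(n-1)}2$ and $e=d\frac{n(n+1)}2$. The coefficient field $L$, with integers $\mathcal O$, uniformizer $\varpi$ and residue field $k$, is enlarged whenever convenient. In particular the components of local deformation rings are assumed geometrically irreducible.

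Let $\mathcal G_n$ be the group of [CHT, §2.1]. Odd points are those that extend to $G_F\to\mathcal G_n(\overline{\mathbb Q}_p)$ with multiplier $\mu=\varepsilon^{1-n}\delta_{E/F}^n$. A *lift* of $\bar r:G_F\to\mathcal G_n(k)$ always has this multiplier. Its restriction $G_E\to\mathrm{GL}_n$ is denoted by the same letter.

All odd points can be conjugated into lifts of one $\bar r$ extending $\bar\rho$. Indeed, choose an integral model [CHT, Lem. 2.1.5]. A composition series of a maximal stable isotropic subspace of its reduction gives a self-dual flag with semisimple graded pieces. Conjugating by a cocharacter that splits this flag, evaluated at a root of $\varpi$, makes the reduction semisimple. The residual pairing is then unique up to isomorphism over $\bar k$, since $p$ is odd.

A lift is *enormous* if its restriction to $G_{E(\zeta_{p^\infty})}$ is absolutely irreducible and is regular semisimple on a dense subset. This implies the condition of the same name in [NT].

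## 2. A lemma on nilpotent pencils

This section contains the dimension estimate behind Proposition 4.1. The argument is modelled on the isotropy of the global nilpotent cone [Lau].

Let $\mathfrak h=M_n(\mathcal O_F/p)\otimes\overline{\mathbb F}_p$, a product of $d$ matrix algebras, and let $\mathsf F$ be its Frobenius morphism.

**Lemma 2.1.** *The variety $Y=\{x\in\mathfrak h: x+t\,\mathsf Fx\text{ is nilpotent for all }t\}$ has dimension at most $\nu$.*

*Proof.* Shrink a component of $Y$ to an open subset $Y_0$ lying in one nilpotent orbit $O$. Let $W\subset O\times\mathsf FO$ be the closure of the set of conjugates of the pairs $(x,\mathsf Fx)$, $x\in Y_0$. If $g$ conjugates one such pair to another, then $g^{-1}\mathsf F(g)$ centralizes $\mathsf Fx$. The Lang map is finite, so $\dim W\ge\dim Y_0+\dim O$. It suffices to show that $\dim W\le\dim O+\nu$.

Let $\kappa$ be the function field of $W$ and $(x,y)$ its generic point. For nilpotent $u\in\mathfrak h(\kappa)$, choose $g$ with $g^{-1}ug$ strictly upper triangular and put
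$$\theta(u)=\mathrm{tr}(u\,dg\,g^{-1})\in\Omega^1_\kappa .$$
This is unchanged when $g$ is multiplied on the right by an upper triangular or a permutation matrix. By the Bruhat decomposition it is independent of $g$. Taking a Jordan basis shows that $d\theta(u)$ is, up to sign, the pullback of the Kirillov form on the orbit of $u$. For $\mathfrak{gl}_n$ this form is symplectic in every characteristic.

A full flag triangularizing $sx+ty$ at the generic point of $\mathbb P^1_\kappa$ extends to all of $\mathbb P^1_\kappa$. Apply the same formula with $s,t$ constant. It defines a global section of $\mathcal O(1)\otimes\Omega^1_\kappa$, which is linear in $(s,t)$. Hence $\theta(x+y)=\theta(x)+\theta(y)$.

Let $O'$ be the orbit of $x+y$, with the opposite of its Kirillov form. Then $(x,y,x+y)$ embeds an open subset of $W$ as an isotropic subvariety of $O\times\mathsf FO\times O'$. Since $\dim O'\le2\nu$, the lemma follows. ∎

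## 3. Local deformation rings

We need a bound on Sen weights and a flatness criterion at places where $q\equiv1$.

**Lemma 3.1.** *Let $K/\mathbb Q_p$ be finite. There is a constant $C$ with the following property. If $0<\epsilon\le1$ and $\rho:G_K\to\mathrm{GL}_n(\overline{\mathbb Z}_p)$ is trivial modulo $p^\epsilon$, then its Sen weights have absolute value at most $C/\epsilon$.*

*Proof.* Put $K_m=K(\zeta_{p^m})$ and fix $\gamma\ne1$ close to $1$ in $\mathrm{Gal}(K_\infty/K)$. There are $c>0$ and $0<c'\le1$ such that, for large $m$:

- the normalized trace $\widehat K_\infty\to K_m$, and the inverse of $\gamma-1$ on its kernel, lower valuations by at most $cp^{-m}$;
- $\gamma-1$ raises valuations on $K_m$ by at least $c'p^{-m}$.

These are the Tate–Sen estimates with their dependence on $m$. Indeed, modulo $p^{1/p}$ the field of norms identifies $\mathcal O_{K_m}\subset\mathcal O_{\widehat K_\infty}$ with $\varphi^{-m}\mathbf E_K^+\subset\widetilde{\mathbf E}_K^+$. The map $\varphi^m$ turns this into a fixed pair and multiplies valuations by $p^m$. The estimates persist after tensoring with the coefficient field $L'$ of $\rho$.

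Now apply [BeC, §3.2], whose constant $c_1$ may be taken arbitrarily small. It descends $\mathbb C_p\otimes\rho$ to $\widehat K_\infty$, with $\gamma$ acting by a matrix congruent to $1$ modulo $p^{\epsilon/2}$. For some $m$ with $p^m=O(1/\epsilon)$ it descends further to $K_m$, with a matrix congruent to $1$ modulo $p^{p^{-m}}$.

On the resulting $K_m\otimes L'$-module, $\gamma-1$ raises valuations by $c'p^{-m}$. So the linear operator $\gamma^{p^m}-1$ raises them by $c'$. The Sen operator $\log(\gamma^{p^m})/(p^m\log\varepsilon(\gamma))$ therefore has norm $O(p^m)$. ∎

Let $R_v$ be the lifting ring of $\bar r|_{G_{F_v}}$, and put $d_v=[F_v:\mathbb Q_p]$ for $v\mid p$. We use the following facts.

- If $v\nmid p$, then $R_v$ is reduced, flat and equidimensional of relative dimension $n^2$ over $\mathcal O$ [DHKM].
- If $v\mid p$ is split and $\zeta_p\notin F_v$, then $R_v$ is a flat domain of relative dimension $n^2(1+d_v)$. Over any $p$-adic field, the lifts with $H^2(\mathrm{ad})=0$ are dense in the generic fibre [BIP].
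- Potentially semistable lifting rings have relative dimension at most $n^2+d_v\frac{n(n-1)}2$, with equality for regular weights [Ki].
- All these rings are regular at automorphic points [Al1], [Ca].

Call $v\nmid p$ *trivial* if it splits in $E$, if $\bar\rho$ is trivial at $v$, and if its norm $q$ is congruent to $1$ modulo a power of $p$ exceeding $n^2(n+1)$. A lift at such a place is given by the images $\Phi,\Sigma$ of a Frobenius element $\sigma$ and a tame generator $\tau$, subject to $\Phi\Sigma\Phi^{-1}=\Sigma^q$. A *unipotent component* is an irreducible component of the locus where $\Sigma$ is unipotent.

Let $\Delta$ be the $p$-part of $(\mathbb F_q^\times)^n$, with generators $\delta_1,\dots,\delta_n$. Write $t_i(\sigma)=\alpha_i$ and $t_i(\tau)=\delta_i$. Define $R_v^\Delta$ as the quotient of $R_v[\alpha_1,\dots,\alpha_n][\Delta]$ by the relations $\det(X-\Phi)=\prod(X-\alpha_i)$ and
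$$(r(g_1)-t_1(g_1))\cdots(r(g_n)-t_n(g_n))=0\qquad(g_i\in\{\sigma,\tau\}).\tag{1}$$
Put $R_v^{\rm Iw}=R_v^\Delta/(\delta_i-1)$. Let $\mathsf J$ be the nilpotent Jordan block of size $n$, and let $\mathfrak x$ be the prime given by the $k[[t]]$-point $(\Phi,\Sigma)=(1+t\mathsf J,1)$. Put $\bar R=(R_v^{\rm Iw}/\varpi)_{\mathfrak x}$. The depth of an arbitrary module is defined by local cohomology.

**Proposition 3.2.** *Let $H$ be an $(R_v^\Delta)_{\mathfrak x}$-module. Put $H^{\rm Iw}=H/(\delta_i-1)$ and $\bar H=H^{\rm Iw}/\varpi$. Assume that $H/\varpi$ is flat over $k[\Delta]$, that $H^{\rm Iw}$ has no $\varpi$-torsion, and that $\operatorname{depth}\bar H_{\mathfrak p}\ge\dim\bar R_{\mathfrak p}$ for all primes $\mathfrak p$ of $\bar R$. Then the $\varpi$-adic completion of $H^{\rm Iw}$ is flat over $R_v^{\rm Iw}$.*

*Proof.* Take the $k$-scheme of commuting pairs $(\Phi,\Sigma)$ with a factorization $\det(X-\Phi)=\prod(X-\alpha_i)$. Complete it at $(1,1)$ and let $\tilde R$ be the local ring at $\mathfrak x$. There $\Phi$ is cyclic, so $\tilde R$ is regular and $\Sigma=f(\Phi)$ for a unique polynomial $f$ of degree less than $n$. Put $\delta_i=f(\alpha_i)$. Commuting pairs with $\Sigma$ unipotent form a variety of dimension $n^2$, so the $\delta_i-1$ form a regular sequence.

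For $a\le n+1$, the rings $\tilde R$ and $(R_v^\Delta/\varpi)_{\mathfrak x}$ agree modulo the elements $(\delta_i-1)^a$. Indeed, in the second quotient (1) gives $(\Sigma-1)^{n^2a}=0$, so $\Sigma^q=\Sigma$ and $\Sigma=f(\Phi)$. It then gives $(f(\alpha_i)-\delta_i)\prod_{j\ne i}(\Phi-\alpha_j)=0$, whence $\delta_i=f(\alpha_i)$.

Thus $H_a=H/(\varpi,(\delta_i-1)^a)$ is an $\tilde R$-module. The complex $K_a=H_a\otimes^{\mathbf L}_{\tilde R}\bar R$ computes its Koszul homology. By flatness over $k[\Delta]$, the map $K_{a+1}\to K_a$ is the identity of $\bar H$ in degree $0$ and is zero on homology in degrees $1,\dots,n$. A composite of $n$ such maps kills the truncation $\tau_{\ge1}$. Hence $K_{n+1}\to K_1$ factors through $\bar H$, and $\bar H$ is a direct summand of $K_1$. Since $\tilde R$ is regular, $\bar H$ has finite flat dimension over $\bar R$.

By the depth hypothesis, a system of parameters of the Cohen–Macaulay ring $\bar R_{\mathfrak p}$ has no higher Koszul homology on $\bar H_{\mathfrak p}$. The quotient of $\bar H_{\mathfrak p}$ by it has finite flat dimension over an Artinian local ring, so it is free. Thus $\mathrm{Tor}_{>0}^{\bar R}(\bar H,\kappa(\mathfrak p))=0$ for all $\mathfrak p$, and $\bar H$ is flat. By the fibrewise criterion each $H^{\rm Iw}/\varpi^j$ is flat over $R_v^{\rm Iw}/\varpi^j$. The limit is flat by [Stacks, Tag 0912]. ∎

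**Lemma 3.3.** *The closure $Z_0$ of the $\mathcal O[[t]]$-point $(\mathrm{diag}(1,q,\dots,q^{n-1})+t\mathsf J,\,1)$ contains $\mathfrak x$ and lies in every unipotent component.*

*Proof.* Before completion, the components are indexed by the generic Jordan type of $\Sigma$. Their special fibres are irreducible and generically reduced [Ta, §1], [Th1, Lem. 3.15]. These fibres are cones with vertex $(1,1)$, so the components remain irreducible after completion. For the given $\Phi$, the equation $\Phi\mathsf N\Phi^{-1}=q\mathsf N$ has solutions of every Jordan type, and they can be scaled to zero. ∎

## 4. Hecke algebras and completed homology

In this section we assume Hypothesis 1.1 and compute the depth of completed homology.

By (4) there is a place $u\notin S$, split in $E$, with $\bar\rho(\mathrm{Frob}_u)$ scalar and $q_u\not\equiv1\bmod p$. All lifts are unramified at $u$, so we may add it to $S$. All level subgroups will be Iwahori at $u$. Arithmetic stabilizers then have order prime to $p$.

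We use the standard results on base change and Galois representations [Lab], [KMSW], [Ca], [BC2].

- An automorphic representation $\pi$ of $G$ has a polarized de Rham representation $\rho_\pi$. It has the expected weights and matches $\pi$ at split places up to semisimplification.
- If $\rho_\pi$ is irreducible, the base change of $\pi$ is cuspidal. Then $\rho_\pi$ is odd and pure, and the compatibility includes monodromy.
- Every automorphic point is $\rho_\pi$ for some $\pi$ that is unramified wherever $E$ and $\rho_\pi$ are.

Fix a tame level. Let $M$ be the completed homology of $G$ localized at $\bar\rho$, assumed nonzero, and let $(\mathbb T,\mathfrak m)$ be its Hecke algebra. This is a reduced quotient of a pseudodeformation ring. The module $M$ is finite projective over the Iwasawa algebra of $\mathrm{GL}_n(\mathcal O_F\otimes\mathbb Z_p)$.

Let $K=1+pM_n(\mathcal O_F\otimes\mathbb Z_p)$ and $\Lambda=\mathbb Z_p[[K]]$, with maximal ideal $J$. Elements of the distribution algebra $\mathcal D$ are series $\sum c_\alpha b^\alpha$, where $b_i=g_i-1$ for a basis $(g_i)$ of $K$. The valuation $w=\min(v_p(c_\alpha)+|\alpha|)$ induces the $J$-adic filtration on $\Lambda$, and $\mathrm{gr}(\Lambda/p)$ is the coordinate ring of $\mathfrak h$ over $\mathbb F_p$ [ST].

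We have $\mathfrak m^CM\subset JM$ for some $C$, so rigid analytic functions on the generic fibre of $\mathbb T$ act on $\mathcal D\otimes_\Lambda M$. Polynomials are dense among locally analytic functions. This gives:

(∗) An equivariant endomorphism of $\mathcal D\otimes_\Lambda M$ that vanishes on the classical forms of all algebraic weights is zero. The same holds with $K$ replaced by $\mathrm{GL}_n(\mathcal O_F\otimes\mathbb Z_p)$.

**Proposition 4.1.** *The $\Lambda$-module $M/\mathfrak mM$ has dimension at most $\nu$. Consequently $\mathfrak m$ contains an $M$-regular sequence $\varpi,f_1,\dots,f_e$.*

*Proof.* Let $z$ be a central element of degree $j$ in the enveloping algebra of $\mathrm{Lie}\,K$, whose symbol is an integral invariant polynomial with reduction $\bar z$.

*An equation for $z$.* On classical forms, $z$ acts by a symmetric polynomial $s$ of degree $j$ in the Hodge–Tate weights. By Sen theory in families, $s$ is an analytic function on the normalization of the generic fibre of $\mathbb T$ ([BC1, §§7.5, 7.8], [DPS]).

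Let $x$ be a point at which all elements of $\mathfrak m$ have valuation at least $\epsilon$. Let $I$ be the augmentation ideal of $\ker\bar\rho\cap G_{F_v}$, for $v\mid p$. The Cayley–Hamilton algebra $\mathcal E$ over $\mathbb T$ is finite [WE], so $I^C\subset\mathfrak m\mathcal E$ for some $C$. If $V$ is a stable lattice in $\rho_x$, then $I$ acts as zero modulo $p^{\epsilon/C}$ on $\sum_{i<C}p^{-i\epsilon/C}I^iV$. Lemma 3.1 gives $|s(x)|=O(\epsilon^{-j})$.

Multiply together the characteristic polynomials of $s$ over Noether normalizations of the components of $\mathbb T$. By (∗) and Cauchy's inequalities, we obtain on $\mathcal D\otimes M$ an identity
$$z^b+a_1z^{b-1}+\dots+a_b=0.\tag{2}$$
Here $a_l$ is a power series in finitely many elements of $\mathfrak m$, whose coefficients in degree $i$ have valuation at least $-jl\log_p(1+i)-O(1)$.

*Leading terms.* Put $\ell=jb$ and fix $0\le i\le\ell$. For large $m$, set $V=\ell m+i$ and $g=(\ell-i)p^m+ip^{m+1}$.

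Expand $z^b$ as an ordered polynomial in the series $\log(1+b_1),\log(1+b_2),\dots$. By convexity, a term with denominator $p^V$ has degree at least $g$. Equality holds exactly for products of $\ell-i$ terms of degree $p^m$ and $i$ terms of degree $p^{m+1}$. Each further power of $p$ in the denominator raises the minimal degree by at least $(p-1)p^m$. Therefore
$$p^Vz^b=z'+z'',\qquad z'\in\Lambda,\quad w(z'')\ge g+p^m .$$
Moreover $z'\bmod p$ lies in $J^g$, and its symbol in degree $g$ is the coefficient of $t^i$ in $\bar z(\mathsf F^mx+t\,\mathsf F^{m+1}x)^b$.

Truncate $a_l$ and $z^{b-l}$ in degree $p^{m+c}$, with $c$ a large constant. The tails contribute terms with $w\ge g+p^m$. For a constant $B_0$, multiplication by $p^{j(b-l)m+B_0}$ puts the truncation of $z^{b-l}$ in $\Lambda$. Likewise, multiplication by $p^{jlm+B_0}$ puts the truncation of $a_l$ in $\mathfrak m^{\lfloor m/2\rfloor}$. So (2) gives a constant $B$, independent of $m$, such that each basis vector $\mathbf e$ of $M$ satisfies
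$$p^Bz'\mathbf e\in\mathfrak m^{\lfloor m/2\rfloor}M+J^{g+p^m}M.\tag{3}$$

*Reduction modulo $\mathfrak m$.* By Artin–Rees for the centrally generated ideal $\mathfrak m$, there is $A$ such that $p^B$ embeds $M/\mathfrak mM$ in $M/(\mathfrak m^A+p^B\mathfrak m)M$. Apply Artin–Rees for $J$ to this fixed embedding. Then (3) gives $z'\mathbf e\in J^{g+1}(M/\mathfrak mM)$ for large $m$.

Thus $\bar z(\mathsf F^mx+t\,\mathsf F^{m+1}x)=0$ on the support of $\mathrm{gr}(M/\mathfrak mM)$. Let $\bar z$ run through the $\mathbb F_p$-coordinates of the coefficients of the characteristic polynomial. We find that $\mathsf F^m$ maps this support into $Y$, and Lemma 2.1 gives the bound.

Finally, $M$ is a Cohen–Macaulay $\Lambda$-module of dimension $1+e+\nu$. Its quotient by a regular sequence of length $i\le e$ in $\mathfrak m$ is Cohen–Macaulay, hence pure, of dimension greater than $\nu$ [GN, Appendix A]. It therefore has no $\mathfrak m$-torsion. It has finitely many associated primes in $\mathbb T$, so the sequence can be extended. ∎

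**Proposition 4.2.** *Enormous automorphic points are dense in $\operatorname{Spec}\mathbb T$.*

*Proof.* Fix an algebraic weight such that, at one embedding, disjoint nonempty sets of Hodge–Tate weights have different averages. Fix $v\mid p$ and a matrix $\beta$ over the residue field at $v$ with irreducible characteristic polynomial. It defines a character $\theta_a$ of order $p$ of the congruence subgroup of level $p^a$. Any irreducible representation of $\mathrm{GL}_n(F_v)$ containing $\theta_a$ is supercuspidal.

As $\theta_a\equiv1\bmod\varpi$, an equivariant endomorphism of $M$ that kills the forms of our weight and of type $\theta_a$, for all $a$, is divisible by $\varpi$. Repeating the argument shows that it is zero. So these forms give a dense set of irreducible automorphic points. This is the method of [EP].

Crystalline points are dense by (∗). They have no self-twist by a nontrivial character of $\mathrm{Gal}(E(\zeta_{p^\infty})/E)$, since such a character is ramified at $v$. Only finitely many characters can be self-twists. We may therefore discard the points having one, and those that remain are irreducible over $E(\zeta_{p^\infty})$.

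For such a point, let $\mathbf M$ be the Zariski closure of the group generated by the scalars and the image of $G_{E(\zeta_{p^\infty})}$. By purity, no cyclotomic character of infinite order occurs in a tensor power of the adjoint representation. So $\mathbf M$ contains the identity component of the full monodromy group. By Sen's theorem it contains the Hodge–Tate cocharacter $h$.

Each component of $\mathbf M$ contains a matrix $g$ that is monomial in the eigenbasis of $h$. Our choice of weights makes $gh(t)$ regular semisimple for general $t$. Hence the point is enormous. ∎

**Corollary 4.3.** *The ring $\mathbb T$ is equidimensional of dimension $1+e$, and $M$ has nonzero fibre at each of its points. Crystalline automorphic points are Zariski dense in its rigid generic fibre.*

*Proof.* At an enormous automorphic point, the polarized deformation space is smooth of dimension $e$, by [NT] and [Al1] (see [HS, §8]). So $\dim\mathbb T\le1+e$, and the sequence of Proposition 4.1 can be chosen to be a system of parameters.

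Then $M$ is topologically free over $A=\mathcal O[[f_1,\dots,f_e]]$. It follows that $\mathbb T$ is finite and torsion-free over $A$, and that $M$ embeds in a product of copies of $\mathrm{Hom}_A(\mathbb T,A)$. In particular $M$ has a faithful finitely generated quotient, so all its fibres are nonzero.

By (∗), an analytic function vanishing at the crystalline classical points kills $\mathcal D\otimes M$. Since $\mathcal D$ is faithfully flat over $\Lambda[1/p]$ [ST], the function vanishes everywhere. Finally, the reducible locus is nowhere dense. ∎

## 5. Deformation spaces and ultraprimes

The aim of this section is Proposition 5.5, which joins two given lifts. Of Hypothesis 1.1, only condition (4) is used.

Call a finite $\mathbb Z_p[G_F]$-module $A$ *admissible* if $G_{E_0}$ acts on it through a $p$-group, and put $A^*=\mathrm{Hom}(A,\mu_{p^\infty})$. Call a finite Galois extension $\mathcal K/F$ *admissible* if $\mathrm{Gal}(\mathcal KE_0/E_0)$ is the product of a $p$-group and an abelian group. Cyclotomic fields, fields cut out by lifts of $\bar r$ to finite rings, and composita of these are admissible.

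**Lemma 5.1.** *If $A$ and $\mathcal K$ are admissible, then $H^0(F,A^*)=0$ and $H^1(F,A^*)\to H^1(\mathcal K,A^*)$ is injective. A class in $H^2(F,A)$ that is everywhere locally trivial is zero.*

*Proof.* Enlarge $\mathcal K$ so that it contains $E_0(\zeta_p)$ and splits $A$ and $A^*$. By (4), $\mathrm{Gal}(\mathcal K/E_0)$ has a central element of order prime to $p$ that acts on $A^*$ by a scalar not congruent to $1$. So $A^*$ has no cohomology for this group, and hence none for $\mathrm{Gal}(\mathcal K/F)$. The last claim follows from Chebotarev's theorem and Poitou–Tate duality. ∎

The next lemma is Neukirch's trick [Ne], with a bound on the number of places.

**Lemma 5.2.** *Let $A$ be an $\mathbb F_p[\mathrm{Gal}(E_0/F)]$-module spanned over $\mathbb F_p$ by $X_1,\dots,X_s$. Let $\mathcal K$ be admissible and $g_1,\dots,g_s\in G_{E_0(\zeta_p)}$. Let $T\supset S$ be finite and $y\in\bigoplus_{v\in T}H^1(F_v,A)$.*

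*Then $y$ is the restriction of a class $\xi\in H^1(F,A)$ that is unramified outside $T$ and $2s$ further places, two for each index $a$. At the places of index $a$, there are a Frobenius element $\sigma$ and a tame generator $\tau$ with $\sigma|_{\mathcal K}=g_a$, $\xi(\sigma)=0$ and $\xi(\tau)=X_a$.*

*Proof.* We may assume that $\mathcal K$ contains $E_0(\zeta_p)$ and is unramified outside $T$. We construct inductively classes $\xi_j$ and places $v_{j,a}$, with Frobenius elements $\sigma_{j,a}$ equal to $g_a$ on $\mathcal K$. The class $\xi_j$ is to equal $y/2$ on $T$, to ramify elsewhere only at the $v_{j,a}$, with $\xi_j(\tau)=X_a$ there, and to satisfy
$$\xi_i(\sigma_{j,a})=\xi_j(\sigma_{i,a})=-\xi_i(\sigma_{i,a})\qquad(i<j).$$

Let $\mathcal K_j/\mathcal K$ be cut out by the $\xi_i$ with $i<j$. It is admissible, and its inertia groups show that its Galois group is $A^{j-1}$. So the conditions on the $\xi_i(\sigma_{j,a})$ can be met by prescribing the $\sigma_{j,a}$ on $\mathcal K_j$.

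Let $T_j$ consist of $T$ and the places already chosen. By Poitou–Tate duality, $\xi_j$ exists as soon as $\eta\mapsto\sum_a\langle X_a,\eta(\sigma_{j,a})\rangle$ equals a certain linear form on $H^1(G_{F,T_j},A^*)$. Moving the $\sigma_{j,a}$ by $G_{\mathcal K_j}$ changes this form by the elements of a subgroup, whose annihilator is zero by Lemma 5.1. So every form is attained, and Chebotarev's theorem supplies the places.

There are $i<j$ with $\xi_i(\sigma_{i,a})=\xi_j(\sigma_{j,a})$ for all $a$. Take $\xi=\xi_i+\xi_j$. ∎

Fix a nonprincipal ultrafilter $\mathcal U$ on $\mathbb N$. Limits in $N$, and the words "almost all $N$", refer to $\mathcal U$. An *ultraprime* is a sequence $v=(v_N)$ of places outside $S$, split in $E$, whose norms tend to $1$ in $\mathbb Z_p$. It comes with chosen Frobenius elements and tame generators.

Let $Q$ be a finite set of ultraprimes. Let $G_N$ be the Galois group over $F$ of the maximal pro-$p$ extension of $F(\bar r,\zeta_p)$ unramified outside $S\cup Q_N$. Let $G_N^{(j)}$ be its quotient by the $j$-th Frattini subgroup of the pro-$p$ kernel. The orders of these groups are bounded independently of $N$, so
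$$\Gamma_Q=\varprojlim_j\ \prod\nolimits_{\mathcal U}G_N^{(j)}$$
is a topologically finitely generated profinite group. It receives $G_{F_v}$ for $v\in S$ or $v\mid\infty$, and it contains commuting elements $\sigma_v,\tau_v$ for $v\in Q$.

Let $\Gamma_Q^0$ be the kernel of $\Gamma_Q\to\mathrm{Gal}(E(\zeta_{p^\infty})/F)$. Each element of $\Gamma^0_Q$ is the Frobenius element of a new ultraprime. A *point of level $Q$* is a lift of $\bar r$ to $\Gamma_Q$. Points of level $\emptyset$ are lifts in the usual sense. Enormous points are defined using $\Gamma_Q^0$.

For $v\in Q$, let $R_v$ classify commuting pairs lifting $(\bar\rho(\sigma_v),1)$. The commuting scheme is smooth of relative dimension $n^2+n$ wherever one of the two matrices is regular semisimple. Let $X_Q$ be the spectrum of the ring classifying points of level $Q$ with a framing at each element of $S\cup Q$. It maps to the spectrum of $R_{S\cup Q}=\widehat\bigotimes_{v\in S\cup Q}R_v$.

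For the next lemma, let $(B,\mathfrak m)$ be a complete noetherian local $\mathcal O$-algebra with residue field $k$, and let $\mathcal A\subset M_n(B)$ be a subalgebra. Let $\mathcal G\subset\mathcal G_n(B)$ be a closed subgroup that contains $1+\mathfrak m\mathcal A$ and whose adjoint action preserves $\mathcal A$. "Modulo $\mathfrak b$" means modulo $1+\mathfrak b\mathcal A$.

**Lemma 5.3.** *Let $\mathfrak b\subset\mathfrak m^{h+1}$, and let $r_0$ be a point of level $Q$ with values in $\mathcal G$ modulo $\mathfrak m^h\mathfrak b$. Suppose given:*

- *elements $g_1,\dots,g_s\in\Gamma_Q^0$ such that the $r_0(g_i)$ lie in $\mathcal A$ and span a $B$-module containing $\mathfrak m^h\mathcal A$;*
- *lifts to $\mathcal G$ of the local components of $r_0$ at $S\cup Q$.*

*Then there is a $\mathcal G$-valued point $r\equiv r_0\bmod\mathfrak b$, of some level $Q\cup Q'$, with these local components up to conjugation by $1+\mathfrak b\mathcal A$. For $v\in Q'$ we have*
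$$r(\tau_v)=1+a_v\,r(\sigma_v),\qquad a_v\in\mathfrak b.$$
*Each such $\sigma_v$ has the same image as some $g_i$ under $r_0$, and under any finite set of other points fixed in advance.*

*Proof.* For an admissible $\Gamma_Q$-module $A$, put $\mathrm{Ob}(A)=H^1(\Gamma_Q,A^*)^\vee$. This functor is right exact by Lemma 5.1.

Consider a lifting problem with kernel $A$, in which local solutions are prescribed up to conjugacy at $S\cup Q$ and up to unramified cocycles elsewhere. It comes from a problem about finite groups, so it makes sense for almost all $N$. By Lemma 5.1 it has a global solution if the local conditions are ignored. Pairing the local discrepancies with global classes gives an element of $\mathrm{Ob}(A)$, functorial in $A$. By Poitou–Tate duality the problem is solvable exactly when this element is zero.

Put $A_0=\mathcal A/\mathfrak m^{h+1}\mathcal A$. Let $\mathcal N\subset\Gamma_Q^0$ be the common kernel of $r_0$ and the other given points. For $g\in g_i\mathcal N$ define $o_g\in\mathrm{Ob}(A_0)$ by $o_g(\eta)=\langle r_0(g),\eta(g)\rangle$. If $\eta$ is orthogonal to every $Bo_g$, then $\mathfrak m^h\eta$ vanishes on $\mathcal N$, so it is zero by Lemma 5.1. Hence finitely many $o_g$ span a module containing $\mathfrak m^h\mathrm{Ob}(A_0)$. Let $Q'$ consist of ultraprimes with these Frobenius elements.

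Suppose we have a solution modulo $\mathfrak m^h\mathfrak c$, where $\mathfrak c=\mathfrak m^j\mathfrak b$. For $j=0$ we take $r_0$ and $a_v=0$. We try to lift its reduction modulo $\mathfrak c$ to a solution modulo $\mathfrak m^{h+1}\mathfrak c$. The kernel is $A=\mathfrak c\mathcal A/\mathfrak m^{h+1}\mathfrak c\mathcal A$.

Since $a_vA=0$, the local solutions at $v\in Q'$ with a given $a_v$ form a torsor under unramified cocycles. With the $a_v$ unchanged, the obstruction comes from $\mathfrak m^hA$. So it lies in $\sum_{c\in\mathfrak c}c_*\mathfrak m^h\mathrm{Ob}(A_0)$, where $c_*$ is induced by multiplication by $c$. Replacing $a_v$ by $a_v+c$ changes it by $\pm c_*o_{\sigma_v}$. We can therefore make it zero, and pass to the limit over $j$. ∎

**Lemma 5.4.** *Let $x$ be an enormous point of level $Q$ over $V=\mathcal O$ or $k[[t]]$. Let $\Omega\subset\Gamma_Q^0$ be a dense subset on which $x$ is regular semisimple. Let $Q'$ be a large enough finite set of ultraprimes with Frobenius elements in $\Omega$.*

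*Then near $x$, the scheme $X_{Q\cup Q'}$ is defined in a power series ring over $R_{S\cup Q}$ by equations with independent relative differentials. Its relative dimension is $n^2-\nu+(n^2+n)|Q'|$.*

*Proof.* Obstruction theory and the Euler characteristic formula present $X_{Q\cup Q'}$ over $R_{S\cup Q\cup Q'}$ with $n^2-\nu$ more variables than equations, as in [CHT, §§2.2–2.3]. The rings $R_v$, $v\in Q'$, are smooth at $x$. So it suffices to show that the relative tangent space has the stated dimension.

Let $A_j$ be the adjoint module modulo the $j$-th power of a uniformizer of $V$. By the Greenberg–Wiles formula, it is enough to bound independently of $j$ the group of classes in $H^1(\Gamma_Q,A_j^*)$ that are trivial at $Q'$.

The argument with the $o_g$ shows that classes trivial at every element of $\Omega$ have bounded exponent. The $V$-module $\varinjlim_jH^1(\Gamma_Q,A_j^*)$ is Artinian, so finitely many elements of $\Omega$ suffice. ∎

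A morphism is *regular* if it is flat with geometrically regular fibres.

**Proposition 5.5.** *Let $x_1,x_2$ be enormous points over $\mathcal O$, of levels $\emptyset$ and $Q_0$. Let $a\ge1$. Assume that for $v\in Q_0$ both $x_i(\sigma_v)$ are regular semisimple, and that $x_2(\tau_v)=1+a_vx_2(\sigma_v)$ with $a_v\in p^a\mathcal O$.*

*Then there are $Q\supset Q_0$, framings of the $x_i$, and an absolutely irreducible point $y\in X_Q(k[[t]])$ above the closed point of $\operatorname{Spec}R_S$, with the following properties.*

1. *The map $X_Q\to\operatorname{Spec}R_S$ is regular at $y$. For each domain $D$ finite over $R_S$, the scheme $X_Q\otimes D$ has a unique component $X(D)$ through $y$. Its dimension is $\dim D+n^2-\nu+(n^2+n)|Q|$.*
2. *Let $D$ be an integral quotient of $R_S$ on which $x_i$ defines a regular point. Then $X(D)$ is the only component of $X_Q\otimes D$ through $x_i$.*
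3. *For the quotient $D=\mathcal O$ given by $x_2$, the scheme $X(D)$ has a point $x'\equiv x_2\bmod p^a$ such that, for all $v\in Q$, $x'(\sigma_v)$ is regular semisimple and $x'(\tau_v)\in1+p^a\mathcal O[x'(\sigma_v)]$.*

*Proof.* Put $B=(\mathcal O\times_k\mathcal O)[[t]]$. We extend $(x_1,x_2)$ from $B/t$ to $B$, and take for $y$ the reduction to $k[[t]]$. Fix a matrix $Y$ that is regular semisimple modulo $\varpi$. We prescribe the following local lifts.

- At $v\in S$ the lift is constant in $t$.
- At $v\in Q_0$ take $\Phi=(x_1,x_2)(\sigma_v)+tY$ and $\Sigma=1+(0,a_v)\Phi$.
- Add two ultraprimes with trivial Frobenius element, and take the lifts $(1+tY_i,1)$ there. Choose $Y_1,Y_2$ so that modulo $\varpi$ they generate $M_n(k)$ and each has distinct nonzero eigenvalues.

For any extension with these local components, the span of the image of $\Gamma^0$ contains a fixed power of $t$ times $M_n(B)$. Modulo $t$, it contains a fixed power of $\varpi$ times $M_n(B/t)$. So it contains $\mathfrak m^hM_n(B)$, with $h$ independent of the extension and of its level.

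Moreover $y$ will be enormous. Indeed, the Zariski closure of the image of any open subgroup of $\Gamma^0$ contains two maximal tori that generate $\mathrm{GL}_n$.

We lift from $B/t\mathfrak m^j$ to $B/t\mathfrak m^{j+1}$ for $j=0,\dots,2h$. At index $N$, work modulo an open ideal that tends to zero. Choose any lift, using Lemma 5.1. Correct it by Lemma 5.2, with $g_a=1$ and with $\mathcal K$ containing $\zeta_{p^N}$ and the field of this lift.

The number of new places is independent of $N$, so they form finitely many ultraprimes. At each of them $\Phi=1$. For the later steps, prescribe there $\Phi=1$ and any lift of $\Sigma$ that is regular semisimple at $y$.

Lemma 5.3, with $\mathfrak b=t\mathfrak m^{h+1}$, now gives a point over $B$. We take the $g_i$ regular semisimple for $x_1$ and $x_2$. At the ultraprimes just added, replace $\Phi$ by $\Phi+t^bY$ with $b$ large, keeping the relation $\Sigma=1+a_v\Phi$. Apply Lemma 5.3 again, with $\mathfrak b=t\mathfrak m^{b-h-1}$ and with the $g_i$ regular semisimple for $y$ as well.

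At each ultraprime, $y$ is now a smooth point of the commuting scheme, and each $x_i$ is either a smooth point or $(1,1)$. Finally, add a set $Q'$ that satisfies Lemma 5.4 for $x_1$, $x_2$ and $y$.

(1) Regularity and the dimension follow from Lemma 5.4. The normalization $\tilde D$ of $D$ is local. The ring $\mathcal O_{X_Q,y}\otimes\tilde D$ is normal by regularity, and it is local because $k$ is algebraically closed in $k((t))$. So it is a domain, and so is its subring $\mathcal O_{X_Q,y}\otimes D$.

(2) The commuting variety is a geometrically irreducible cone with vertex $(1,1)$. By Lemma 5.4, the completed local ring of $X_Q\otimes D$ at $x_i$ therefore has irreducible spectrum. The unique component through $x_i$ contains the corresponding branch $\operatorname{Spec}\mathcal O[[t]]$ of $\operatorname{Spec}B$. So it contains $y$.

(3) Use Lemma 5.4 and the implicit function theorem to move each pair $(1,1)$ slightly to a pair $(\Phi,1)$ with $\Phi$ regular semisimple. Keep the other local components outside $Q'$ fixed. At $Q'$ the required condition holds by continuity. ∎

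## 6. Lifts with big image

We construct geometric lifts on prescribed local components, and then approximate arbitrary odd points by enormous ones. Hypothesis 1.1 is in force. The first result is a variant of the theorems of [FKP], with no lower bound on $p$.

**Proposition 6.1.** *For $v\in S$ choose a component of $R_v$ if $v\nmid p$, and a component of a potentially semistable ring of regular weights if $v\mid p$. There are a finite set $T$ of trivial places and an enormous lift $z$ on these components, unramified outside $S\cup T$ and unipotently ramified at $T$.*

*Proof.* Choose a smooth point in characteristic zero on each component. The minus part of $\mathcal O_E^\times\otimes\mathbb Z_p$ is zero. So class field theory gives a global lift of $\det\bar r$ that agrees on inertia with the determinants of these points. After unramified twists of the points, it agrees with them exactly. From now on we fix this determinant, and we put $A_j=\mathfrak{sl}_n(\mathcal O/\varpi^j)$.

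*Local conditions.* Add to $S$ some places split in $F(\bar r)$. Prescribe there unramified lifts whose Frobenius elements are, up to scalars, $\exp(p\varpi^iY)$. Here $0\le i<v_\varpi(p)$, and $Y$ runs through lifts of an $\mathbb F_p$-basis of $A_1$. For any lift conjugate to these modulo $p^2$, the image of $G_{E(\zeta_{p^\infty})}$ contains the congruence subgroup $U\subset\mathrm{SL}_n(\mathcal O)$ of level $p^3$.

Put $\Phi_q=\mathrm{diag}(q,1,q^3,q^5,\dots)$. At the auxiliary places we use conjugates of $(\lambda\Phi_q,\,1+bE_{12})$, with $\lambda$ a scalar, and the component of $R_v$ on which $b$ varies. This component is smooth at these points.

Fix $g_0$ in the kernel of $\bar r$ with $\varepsilon(g_0)$ of infinite order, and replace it by a sufficiently divisible power. Put $q_0=\varepsilon(g_0)$. Using $U$, we can find for any of our lifts an element of cyclotomic character $q_0$ whose image is, up to a scalar, any given $\mathrm{GL}_n(\mathcal O)$-conjugate of $\Phi_{q_0}$. The auxiliary places will have Frobenius elements close to these, so they will be trivial.

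At each local point, the tangent space of the chosen component defines a saturated lattice $\mathcal L_v$ of cocycles. For each $m$ there is $j_0\ge m$ with the following property. If a point of the component is congruent to the given one modulo $\varpi^{j_0}$, and $j\ge j_0$, then its twist by an element of $\varpi^j\mathcal L_v$ is congruent modulo $\varpi^{j+m}$ to another point of the component. This is the implicit function theorem. By compactness, one $j_0$ works for all auxiliary places.

By Lazard's theorem, the groups $H^i(U,A_m)$, $i\le1$, have exponent bounded independently of $m$. Also $U$ acts irreducibly on $\mathfrak{sl}_n(L)$. So there is $h$, depending only on $U$, with the following property. Let $\mathcal K$ be cut out by one of our lifts modulo $\varpi^j$ and by $\zeta_{p^j}$, with $j\ge m$. If a class in $H^1(F,A_m)$ or $H^1(F,A_m^*)$ has order $\varpi^m$, its values on $G_{\mathcal K}$ span at least $\varpi^h$ times the module. Fix $m>2h$.

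*An approximate lift.* Rank one nilpotent matrices span $A_1$. Apply Lemmas 5.1 and 5.2 repeatedly, with $X_a$ conjugate to $E_{12}$ and $g_a$ mapping to the corresponding conjugate of $\lambda\Phi_{q_0}$. We obtain a lift modulo $\varpi^{j_0+m}$ satisfying all the local conditions.

*Selmer groups.* Let $\mathrm{Sel}_j$ and $\mathrm{Sel}_j^*$ be the Selmer and dual Selmer groups of $A_j$ for the $\mathcal L_v$. Add auxiliary places at which the approximate lift is unramified, so as to minimize $\#\mathrm{Sel}_m$. We claim that $\varpi^{m-1}\mathrm{Sel}_m^*=0$.

Suppose that $\eta\in\mathrm{Sel}_m^*$ has order $\varpi^m$. By the Greenberg–Wiles formula, the group of Selmer cocycles in $A_j$ has order $\#A_j\cdot\#\mathrm{Sel}_j^*$. Comparing $j=m$ with $j=m-1$ gives $\xi\in\mathrm{Sel}_m$ of order $\varpi^m$.

Put $\alpha(X)=X_{11}-X_{22}$. Two cosets of proper subgroups cannot cover a $p$-group, as $p$ is odd. So there is a new auxiliary place at which both $\alpha(\xi(\sigma))$ and $\langle E_{12},\eta(\sigma)\rangle$ have valuation at most $h$ with respect to $\varpi$.

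The local condition at this place is $\alpha(\xi'(\sigma))=0$ and $\xi'(\tau)\in\mathcal OE_{12}$. Its first part lowers the length of the Selmer group by at least $m-h$. By reciprocity against $\eta$, allowing the ramification raises it by at most $h$. This contradicts minimality and proves the claim.

The claim says that an obstruction with coefficients in $A_1$ dies in $A_m$. So for $j\ge j_0+m$, a solution modulo $\varpi^j$ can be replaced by one modulo $\varpi^{j+1}$ that agrees with it modulo $\varpi^{j+1-m}$. The limit $z$ is enormous because its image contains $U$. ∎

For a point $x$, let $\mathcal A(x)\subset M_n(L)$ be the span of $x(\Gamma^0)$. Call a semisimple odd point of level $\emptyset$ *general* if $\dim\mathcal A(x)$ is locally maximal among such points. General points are $p$-adically dense among the odd points.

**Lemma 6.2.** *Let $x$ be general. The only multiplicities in $x|_{\Gamma^0}$ come from orthogonal summands $\varrho\oplus\varrho^*$, where $\varrho$ is irreducible and isotropic, $\varrho^*=\varrho^{c\vee}\varepsilon^{1-n}$, and $\varrho|_{\Gamma^0}\simeq\varrho^*|_{\Gamma^0}$. Such a restriction is multiplicity-free, its constituents have dimension at least $2$, and they occur nowhere else in $x$.*

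*Proof.* Write $x$ as an orthogonal sum of irreducible representations and pairs $\varrho\oplus\varrho^*$. Anticyclotomic twists of the summands show that two summands share no constituent over $\Gamma^0$. An irreducible representation is multiplicity-free over $\Gamma^0$, because $\mathrm{Gal}(E(\zeta_{p^\infty})/E)$ is procyclic.

It remains to exclude $\varrho=\mathrm{Ind}_{E_1}^E\psi$, with $\psi$ a character and $E_1\subset E(\zeta_{p^\infty})$. Anticyclotomic twists of $\psi$ would separate $\varrho$ from $\varrho^*$ unless $\psi=\psi^*$ on $\Gamma^0$. In that case, let $F_1$ be the real subfield of $E_1$. The adjoint of $\psi\oplus\psi^*$ is $1\oplus\delta_{E_1/F_1}\oplus\chi\oplus\chi^{-1}$, with $\chi$ totally odd.

If $H^2(G_{F_1,S},L)\ne0$, then $F_1$ has a non-cyclotomic $\mathbb Z_p$-extension, whose characters separate $\psi$ from $\psi^*$.

Otherwise, twist $\psi$ by a general cyclotomic character close to $1$. By Iwasawa's weak Leopoldt theorem and class field theory, the whole of $H^2$ then vanishes. Both $H^1(\chi^{\pm1})$ are nonzero, so $\psi\oplus\psi^*$ has irreducible odd deformations, and these are not scalar on $\Gamma^0$.

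In each case $\dim\mathcal A$ increases, a contradiction. ∎

**Proposition 6.3.** *Let $x$ be a lift satisfying the conclusion of Lemma 6.2, and unramified at a set $T\subset S$ of trivial places. Let $\mathcal Z$ be a finite set of enormous lifts, and let $a\ge1$. There is an enormous point $x_2\equiv x\bmod p^a$, of some level $Q_0$, such that:*

- *for $v\in Q_0$, the matrices $x_2(\sigma_v)$ and $z(\sigma_v)$, $z\in\mathcal Z$, are regular semisimple, and $x_2(\tau_v)=1+a_vx_2(\sigma_v)$ with $a_v\in p^a\mathcal O$;*
- *for $v\in T$, the point $x_2$ is unramified and no ratio of its Frobenius eigenvalues equals $q_v$.*

*Proof.* We modify $x$ finitely many times by Lemma 5.3, with $B=\mathcal O$ and $\mathfrak b\subset p^a\mathcal O$. We always take the $g_i$ regular semisimple for $\mathcal Z$, and we keep the relations $\Sigma=1+a_v\Phi$ at the ultraprimes already introduced.

Write $\mathcal A=\mathcal A(x)$ and $\mathcal A^\circ=\mathcal A\cap M_n(\mathcal O)$. Applied to $\mathcal A^\circ$, the lemma lets us multiply the local components by any $\mathcal A^\times$-valued cocycles close to $1$, without changing $\mathcal A$. We call this a *perturbation*.

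We enlarge $\mathcal A$ to an algebra $\mathcal A'=\mathcal A\oplus\mathfrak n$ twice.

- First, for each pair in Lemma 6.2, replace the diagonal $\mathcal A(\varrho)$ by $\mathcal A(\varrho)\times\mathcal A(\varrho^*)$. Here $\mathfrak n$ is the sum of the antidiagonals.
- Then $\mathcal A$ is a Levi subalgebra. Take $\mathcal A'=M_n(L)$, with $\mathfrak n$ the sum of the off-diagonal blocks.

In both cases $\mathfrak n$ is a multiplicity-free $\mathcal A$-bimodule, and an open subgroup of $\Gamma_Q$ acts on $\mathcal A'$ through $\mathcal A^\times$.

*Step 1. After a perturbation, $H^2(F_v,\mathcal A')=0$ for all $v\in S$.*

Let $v\mid p$. The local component is a sum of representations induced from the blocks of $\mathcal A$, and we may move the inducing representations freely. By [BIP] we can make their adjoint $H^2$ vanish. Twisting them by characters with general Sen weights deals with the off-diagonal blocks.

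Let $v\nmid p$. In the Weil–Deligne representation, write Frobenius as $s\lambda(q^{1/2})$, where $\lambda$ is a Jacobson–Morozov cocharacter in $\mathcal A^\times$ commuting with inertia. Let $Z$ be the connected centralizer in $\mathcal A^\times$ of inertia and monodromy. The coset $Zs$ contains an element acting on $\mathcal A'$ with finite order. For that element $\mathcal A'$ is pure of weight $0$, so $H^2$ vanishes. This condition is Zariski open in $Zs$, so it holds arbitrarily close to $s$.

At $v\in T$ the new point is still unramified, and so are its small deformations in $\mathcal A'$.

*Step 2. A cocycle.* Let $\mathfrak n_1$ be the sum of one Galois orbit of simple summands of $\mathfrak n$. Complex conjugation has the eigenvalue $-1$ on $\mathfrak n_1$. For an off-diagonal block that it preserves, this holds because $x$ is odd. For an antidiagonal it holds because $-1$ is not an automorphism of the nonabelian Lie algebra $\mathcal A(\varrho)$.

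Consider cocycles $\xi:\Gamma_Q\to\mathfrak n_1$ such that $(1+\epsilon\xi)x$ keeps the relations $\Sigma=1+a_v\Phi$, where $\epsilon^2=0$. These local conditions have the same size as the unramified ones. By the Greenberg–Wiles formula, the cocycles form a space of dimension greater than $\dim\mathfrak n_1$. By inflation–restriction, those that are coboundaries on $\Gamma^0$ form a space of dimension at most $\dim\mathfrak n_1$.

Choose, for each orbit, a cocycle that is not a coboundary on $\Gamma^0$, and let $\xi$ be the sum. Then $(1+\epsilon\xi)x$ on $\Gamma^0$ spans $\mathcal A\oplus\epsilon\mathfrak n$. Indeed, if the span missed an orbit, the corresponding component of $\xi$ would come from a derivation $\mathcal A\to\mathfrak n_1$, and such derivations are inner.

*Step 3. Enlargement.* Scale $\xi$ to take values in a lattice $\mathfrak n^\circ$ stable under $\Gamma_Q$ and $\mathcal A^\circ$. For large $b$, the lattice $\mathcal A_b=\mathcal A^\circ\oplus p^b\mathfrak n^\circ$ is an algebra. There are constants $c,h$, independent of $b$, such that:

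- $(1+p^b\xi)x$ is a homomorphism modulo $1+p^{b-c}\mathcal A_b$;
- its values on $\Gamma^0$ span at least $\varpi^h\mathcal A_b$;
- its local components lift. At $S$ this is because, by Step 1, $\xi$ is tangent to an analytic curve of local lifts.

Apply Lemma 5.3 to $\mathcal A_b$ and to the group $x(\Gamma_Q)(1+\varpi\mathcal A^\circ+p^b\mathfrak n^\circ)$. For large $b$ it gives a point congruent to $x$ modulo $p^a$ whose span is $\mathcal A'$.

We may now assume that $\mathcal A=M_n(L)$. Add two ultraprimes with Frobenius elements near $1$. Perturb so that their images are conjugates of $\exp(p^bY_i)$, where $Y_1,Y_2$ generate $M_n(\mathcal O)$ and each has $\mathbb Q$-linearly independent eigenvalues. The point becomes enormous.

A last perturbation makes all the existing Frobenius elements regular semisimple and gives the condition at $T$. For it we take the $g_i$ regular semisimple for the current point, so the new ultraprimes are regular as well. ∎

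## 7. Patching

This section transports automorphy along the curves of Proposition 5.5. Fix a tame level $K^p$, hyperspecial outside $S$. We treat two cases together.

- **Completed case.** We use completed homology, under Hypothesis 1.1. Put $D_0=R_S$ and $e_0=e$.
- **Classical case.** We use the dual of the space of forms of a fixed weight, with Iwahori level at $p$. Here $p$ may ramify in $F$. Let $D_0$ be the quotient of $R_S$ given by the reduced flat semistable rings at $p$, with weights in a fixed large interval. Put $e_0=0$.

Let $Q$ be a finite set of ultraprimes. At $v\in Q_N$, take the kernel of the map from the Iwahori subgroup to the $p$-part of its finite torus. Let $\Delta_N$ be the product of these $p$-parts. The resulting module $M_N$, localized at $\bar\rho$, is topologically free over $\mathcal O[\Delta_N]$.

The polarized pseudodeformation ring $\mathcal P_N$ of $G_N$ acts on $M_N$. These rings have bounded embedding dimension, and their limit is the corresponding ring $\mathcal P_Q$ of $\Gamma_Q$. Put
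$$\widehat H=\varprojlim_j\ \prod\nolimits_{\mathcal U}M_N/\mathfrak m_{\mathcal P_N}^jM_N .$$
This module need not be finitely generated, even in the classical case. Call a point of $\operatorname{Spec}\mathcal P_Q$, or a point of $X_Q$ above it, *modular* if it lies in the support of a finitely generated quotient of $\widehat H$.

Choose surjections $\mathcal O[[t_1,\dots,t_g]]\to\mathcal P_N$. Put $P=\mathcal O[[\mathbb Z_p^{n|Q|}]][[t_1,\dots,t_g]]$ and $c=g-e_0$. The module $M_N$ has a topologically free resolution of length $c$ over $\mathcal O[\Delta_N][[t_1,\dots,t_g]]$. In the completed case this follows from Proposition 4.1.

The same limit process turns these resolutions into a complex $C$ of completed free $P$-modules, in homological degrees $0,\dots,c$. The completion of $H=H_0(C)$ is $\widehat H$. Let $I\subset P$ be the ideal of limits of elements killing $M_N$. Its elements act null-homotopically on $C$. The ring $P/I$ is a finite $\mathcal P_Q$-algebra, since the diamond operators are roots of the characteristic polynomials of the $\tau_v$.

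**Lemma 7.1.** *Let $\mathfrak p\supset I$ be a prime with $\operatorname{ht}I_{\mathfrak p}\ge c$. Then $C_{\mathfrak p}$ is a flat resolution of $H_{\mathfrak p}$. Each associated prime of $H_{\mathfrak p}$ has height $c$ and lies in the support of a finitely generated quotient of $H$.*

*Proof.* Choose $f=(f_1,\dots,f_c)$ in $I$, regular at $\mathfrak p$. The homotopies give
$$C\otimes\mathrm{Kos}(f)\simeq\bigoplus_iC[i]^{\oplus\binom ci}.$$
At $\mathfrak p$, this complex is quasi-isomorphic to $C/(f)$, which has length $c$. So $H_i(C)_{\mathfrak p}=0$ for $i>0$.

We also get a map
$$H\longrightarrow H_c(C/(f))\subset C_c/(f)\subset\prod P/(f)$$
that is injective at $\mathfrak p$. The annihilator of an element of the product is that of finitely many of its coordinates. So an associated prime of $H_{\mathfrak p}$ is associated to the image of $H$ in some finite power of $P/(f)$. Both claims follow. ∎

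On the absolutely irreducible locus, the map $X_Q\to\operatorname{Spec}\mathcal P_Q$ is regular and raises dimensions by $n^2(1+|S|+|Q|)$. Indeed, apart from the framings, $X_Q$ is a completion of the scheme of $\mathcal G_n$-valued representations. That scheme has finite type over $\mathcal P_Q$ [WE] and is smooth of relative dimension $n^2$ on this locus.

**Lemma 7.2.** *Every absolutely irreducible point of $X_Q$ above the image of $V(I)$ lies in $X_Q\otimes D_0$.*

*Proof.* Only the classical case needs an argument. Choose a topologically finitely generated profinite group that receives the $G_{F_v}$, $v\mid p$, and maps compatibly onto all the $G_N$. In its pseudodeformation space, let $\mathcal Y$ be the closure of the classical points of all the $M_N$. It is $\mathcal O$-flat and contains the image of $V(I)$.

The image of the universal Cayley–Hamilton algebra in the product of these classical representations is compact. Each of its finite quotients is therefore a subquotient of a semistable lattice with weights in our interval. By Liu's theorem [Li], all $\overline{\mathbb Q}_p$-points of $\mathcal Y$ are semistable with weights in that interval.

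The preimage of $\mathcal Y$ in the irreducible part of the lifting space is $\mathcal O$-flat. So it is the closure of its $\overline{\mathbb Q}_p$-points, and the lemma follows. ∎

**Proposition 7.3.** *In Proposition 5.5, suppose that $x_1$ is automorphic of our level and weight. Let $D$ be the component of $D_0$ through $x_1$. Then $X(D)$ is modular. It remains so if, at trivial places where $K^p$ is Iwahori, the factors of $D$ are replaced by any unipotent components.*

*Proof.* By Lemma 7.2 and Proposition 5.5, the components of $V(I)$ at primes above $x_1$ or $y$ have dimension at most $1+e_0+n|Q|=\dim P-c$. So Lemma 7.1 applies there. The point $x_1$ is modular, so it lies on a modular component of $X_Q\otimes D_0$. By Proposition 5.5(2), this component is $X(D)$.

We change one trivial place $v$ at a time. Repeat the construction with the level at $v$ reduced to the kernel of the map to $\Delta$, and with coefficients in $\mathcal O[\Delta]$. Adjoin the Bernstein operators $\alpha_i$ to $P$ as further variables; see [ACC+, §2.2] for these operators. We keep the names $C$ and $H$, and put $\mathbf H=H\otimes_{\mathcal P_Q}\mathcal O_{X_Q,y}$.

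*The ring $R_v^\Delta$ acts on $\mathbf H$.* We first check (1), with the $t_i$ suitably ordered, for a classical point with irreducible Galois representation. Its component at $v$ is induced from twists of Steinberg representations.

If Frobenius has distinct eigenvalues, the exponents of the Jacquet module are the shuffles of the corresponding segments. These are the diagonals of Galois-stable flags, which gives (1). In general, purity allows us to move Frobenius in a Borel subgroup of the reductive centralizer of inertia and monodromy. We move the inducing characters with it, and (1) follows by specialization.

Now multiply (1) by an arbitrary Galois element and take the trace. Multiply the result by a discriminant $\det(\mathrm{tr}(g_ig_j))_{i,j\le n^2}$ that is invertible at $y$. This identity holds at reducible classical points as well, hence on $M_N$ and on $H$. Since $y$ is absolutely irreducible, (1) holds on $\mathbf H$.

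*Proposition 3.2 applies to $\mathbf H_{\mathfrak x}$.* Let
$$\mathbf A=\mathcal O_{X_Q,y}\otimes_{R_S}D_0\otimes_{R_v}R_v^{\rm Iw},$$
a flat $R_v^{\rm Iw}$-algebra. Apply Lemma 7.1 to $C\otimes_{\mathcal O[\Delta]}\mathcal O$. It shows that the support of $\mathbf H^{\rm Iw}$ is a union of $\mathcal O$-flat components of $\operatorname{Spec}\mathbf A$, and that there are no embedded primes. This support is the zero set of the annihilator, and it is also the support of a finitely generated quotient.

In particular $\mathbf H^{\rm Iw}$ has no $\varpi$-torsion. So $C\otimes_{\mathcal O[\Delta]}k$ has no higher homology near $y$, and $\mathbf H/\varpi$ is flat over $k[\Delta]$.

The flat resolution of length $c$ gives $\operatorname{depth}\mathbf H^{\rm Iw}_{\mathfrak s}\ge\dim\mathbf A_{\mathfrak s}$ at every prime $\mathfrak s$. Since $\mathbf A$ is flat over $R_v^{\rm Iw}$, this implies the depth hypothesis. Hence the $\varpi$-adic completion $\mathbf H'$ of $\mathbf H^{\rm Iw}_{\mathfrak x}$ is flat over $R_v^{\rm Iw}$.

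*Conclusion.* Let $D'$ be the product of the factors of $D$ away from $v$. Say that an $\mathcal O$-flat irreducible closed subset $Z\subset\operatorname{Spec}R_v^{\rm Iw}$ *occurs* if $X(D'\times Z)$ lies in the support of $\mathbf H^{\rm Iw}$ near $y$.

Suppose that $Z$ occurs and contains $\mathfrak x$. Let $\mathfrak s$ be the generic point of $X(D'\times Z)$. It specializes to a prime above $\mathfrak x$, so the finitely generated quotient shows that $\mathbf H'\otimes\kappa(\mathfrak s)\ne0$. Thus $\mathbf H'_{\mathfrak s}$ is faithfully flat over the local ring of $R_v^{\rm Iw}$ at $Z$.

Each component of $R_v^{\rm Iw}$ containing $Z$ is therefore dominated by a component of the support passing through $\mathfrak s$. The factors of the latter away from $v$ must be those of $D'$. Hence every component containing $Z$ occurs.

Take for $Z$ the $n!$ subsets above the set $Z_0$ of Lemma 3.3. A component of $R_v^{\rm Iw}$ dominating a unipotent component contains one of them. The locus $\Sigma=1$ contains them all. It is a single component, being a completion of the normal variety $\mathfrak{gl}_n\times_{\mathfrak t/W}\mathfrak t$.

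So we pass from the original component to the locus $\Sigma=1$, and from there to every unipotent component. ∎

**Lemma 7.4.** *Let $x'$ be a modular point as in Proposition 5.5(3). Then $x'\bmod p^a$ is a point of the Hecke algebra of level $K^p$. We may also replace Iwahori level by hyperspecial level at any trivial places where $x'$ is unramified with no Frobenius eigenvalue ratio equal to $q_v$.*

*Proof.* Let $\mathcal F\ne0$ be the module of $\mathcal P_Q$-linear maps $\widehat H\to\mathcal O$, where $\mathcal P_Q$ acts on $\mathcal O$ through $x'$. At the trivial places in question, the centre of the Iwahori–Hecke algebra acts on $\mathcal F$ as on an irreducible principal series. So the spherical part of $\mathcal F$ is nonzero, and we replace $\mathcal F$ by it.

Let $v\in Q$. In the Hecke algebra at $v_N$, the norm tends to $1$. The sums over coroot subgroups that appear in the quadratic and Bernstein relations tend to $0$. So $(\mathbb Z^n\times\mathbb Z_p^n)\rtimes\mathfrak S_n$ acts on $\widehat H$. By local–global compatibility, the generators $\alpha_i,\delta_i$ satisfy
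$$\prod_i(X-\alpha_i^l\delta_i^m)=\det\bigl(X-x'(\sigma_v^l\tau_v^m)\bigr)\quad\text{on }\mathcal F.$$

Write $x'(\tau_v)=1+p^af(x'(\sigma_v))$. Since $x'(\sigma_v)$ is regular semisimple, $\mathcal F[1/p]$ is the sum of $n!$ eigenspaces for the $\alpha_i$, permuted simply transitively by $\mathfrak S_n$. A Vandermonde determinant gives $\delta_i=1+p^af(\alpha_i)$.

Hence $\mathcal F$ contains a surjection $\widehat H\to\mathcal O$ that is fixed by all the groups $\mathfrak S_n$, and fixed modulo $p^a$ by all the $\delta_i$. These are finitely many conditions, so they pass to almost all $N$. We get an eigenform modulo $p^a$, nonzero modulo $\varpi$, with eigenvalues $x'$. It has Iwahori level at $Q_N$ and is fixed by the operators $T_s$ of the simple reflections.

As $1+T_s$ acts on this form by the unit $2$, it is invariant under each minimal parahoric subgroup. So it is spherical at $Q_N$. ∎

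## 8. Automorphy lifting and density

We first apply the classical case, and then the completed case. The next theorem needs only condition (4) of Hypothesis 1.1.

**Theorem 8.1.** *Let $x_1,x_2$ be finitely ramified enormous lifts of $\bar r$ to $\mathcal O$. Suppose that at each place of $E$ above $p$ they lie on a common component of a potentially semistable lifting ring. If $x_1$ is automorphic, so is $x_2$.*

*Proof.* Automorphy descends along solvable totally real extensions of $F$ over which the representation stays irreducible [BGHT, Lem. 1.4]. By [CHT, Lem. 4.1.2] we may make such an extension without changing any image, and so assume the following:

- $4$ divides $d$, and all places of $S$ split in $E$;
- both lifts are semistable at $p$;
- the other places of $S$ are trivial, and both lifts are unipotently ramified there.

Add a place $u$ as in §4. Take Iwahori level at $S$ and the weight of $x_1$. Apply Proposition 5.5 with $Q_0=\emptyset$ and any $a$.

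By Proposition 7.3, $X(D)$ is modular for a component $D$ containing the local restrictions of $x_2$. It contains the point $x'$ of Proposition 5.5(3). By Lemma 7.4, $x_2\bmod p^a$ is a point of a fixed classical Hecke algebra. As $a$ is arbitrary, so is $x_2$. Being irreducible, it is automorphic. ∎

*Proof of Theorems 1.2 and 1.3.* By Proposition 4.2, $\bar r$ has an enormous automorphic lift $x_0$.

The rings $R_v$ with $v\mid p$ are domains. So a component $D$ of $R_S$ is a choice of components at the places of $S$ not dividing $p$. For each $D$, Proposition 6.1 gives an enormous lift $z_D$ on $D$ that lies on the potentially semistable components of $x_0$. It is automorphic by Theorem 8.1.

Let $T$ be the union of the sets of trivial places used for the finitely many $z_D$. Choose $K^p$, hyperspecial outside $S$, such that each $z_D$ occurs at the level obtained from $K^p$ by taking Iwahori subgroups at $T$. Let $\mathbb T$ be the Hecke algebra of level $K^p$.

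Let $x$ be a general odd point and let $a\ge1$. Working with $S\cup T$, apply Proposition 6.3 with $\mathcal Z=\{z_D\}$ to obtain $x_2$. Choose a component $D$ containing its local restrictions at $S$, and apply Proposition 5.5 to $z_D$ and $x_2$.

Use Proposition 7.3 in the completed case, with the unramified component at each place of $T$. It shows that the point $x'$ is modular. By Lemma 7.4, $x\bmod p^a$ is a point of $\mathbb T$.

Thus the kernel of $R^{\rm pol}\to\mathbb T$ vanishes at all general odd points, hence at all odd points. Conversely, odd points are dense in the reduced ring $\mathbb T$ by Proposition 4.2. So $R^{\rm odd}=\mathbb T$, and Corollary 4.3 gives the remaining assertions. ∎

*Proof of Corollary 1.4.* The characters in $\mathrm{ad}\,\bar\rho$ are inverted by $c$, whereas $\bar\varepsilon$ is fixed by $c$ and has order $p-1>2$. This gives condition (4).

Lift the $\bar\chi_i$ to polarized algebraic characters whose sum has regular weights. Choose an inert place $w$ such that a large power of $p$ divides $q_w+1$. Twist by anticyclotomic characters of $p$-power order so that the lifts become pairwise distinct at $w$.

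The global component group of their sum then equals the local one at $w$. By the multiplicity formula for generic parameters [KMSW], a suitable member of the packet at $w$ gives an automorphic representation of $G$. This is condition (3). ∎
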